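\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\E{\mathcal{E}}
\def\zero{{\bf 0}}
\def\cone{\operatorname{cone}}
\def\conv{\operatorname{conv}}
\def\lin{\operatorname{span}}
\def\rank{\operatorname{rank}}

\title{A Counterexample to Kalai's Cascade Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite set $X \subseteq \R^d$, let $T_r(X)$ be the set of points
lying in the convex hulls of $r$ disjoint subsets of $X$. Kalai's cascade
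conjecture asserts that $\sum_{r \ge 1} (1+\dim T_r(X)) \ge |X|$. We
disprove the conjecture with $117$ points in $\R^{13}$, and show that the
sum can fall short by a constant fraction of $|X|$. With an idea used to study
colourful simplicial depth \cite{DHST06}, we also prove that the
sum is never less than $|X|/2$.
\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

Tverberg's theorem says that a large enough set of points in $\R^d$ can be
split into $r$ parts whose convex hulls meet. As $r$ grows, the possible
meeting points form a decreasing sequence of sets, which begins with the
convex hull and ends with the empty set. For generic points the dimensions
of these sets are known. For points in special position the dimension may
drop early, and in the familiar examples the sequence makes up for this by
lasting longer. In 1974 Kalai conjectured that such a loss is always repaid
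in full. This is the {\it cascade conjecture}. It contains Tverberg's
theorem, and it is discussed in the surveys \cite{BK22} and \cite{BS18}.

We approach the conjecture through colourings. Deza, Huang, Stephen and
Terlaky \cite{DHST06} studied how colourful cones cover space by following
a point as it crosses their walls. They also showed that the origin can lie
in the convex hull of every colour and yet in very few colourful simplices.
We use the first idea to show that the sets of meeting points are large,
and the second loosely resembles our way of making them small.

The outcome is that the conjecture is false. If the parts of a partition
are regarded as colours, then in our configurations the meeting point can
leave the origin along a coordinate only when a certain set of points is
colourful. The projective plane of order three provides thirteen sets of
which no three can be colourful together. This gives a counterexample in
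dimension $13$ that can be checked by hand. In the other direction, crossing
walls shows that the conjectured inequality always holds up to a factor of
two. The last section describes some weaker forms of the conjecture that
remain open.

\section{Definitions and Background}\label{se:defs}

\subsection{Tverberg Points}\label{se:tverberg}
Let $X$ be a set of $n$ points in $\R^d$. A point $p$ is an {\it
$r$-Tverberg point} of $X$ if there are pairwise disjoint sets
$A_1, \ldots, A_r \subseteq X$ with $p \in \conv(A_i)$ for every $i$. We
call the $A_i$ the {\it parts}. It makes no difference whether they are
required to cover $X$.

The set $T_r(X)$ of all $r$-Tverberg points is a finite union of polytopes.
Its dimension is the largest dimension of one of these polytopes, with
$\dim \emptyset = -1$. We write:
\begin{equation}\label{eq:t}
t_r(X) = 1+\dim T_r(X) \qquad \text{and} \qquad
t(X) = \sum_{r \ge 1} t_r(X).
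\end{equation}
The sequence $t_1(X), t_2(X), \ldots$ is the {\it cascade} of $X$. It is
non-increasing and vanishes for $r>n$.

\subsection{Colourful Cones and Colourful Sets}\label{se:colourful}
We write $\cone(A)$ for the set of non-negative combinations of the vectors
in $A$, with $\cone(\emptyset)=\{\zero\}$. Given finite lists
$S_1, \ldots, S_N$ of vectors in $\R^N$, a {\it colourful simplicial cone}
is a cone generated by $N$ linearly independent vectors, one from each list.

We also need a combinatorial notion. Let $\E=\{E_1, \ldots, E_d\}$ be a
family of $s$-element subsets of a finite set $V$. If $V$ is coloured with
$s$ colours, we say that $E_j$ is {\it colourful} when it has one element
of each colour. Define $c(\E)$ to be the largest number of members of $\E$
that are colourful in a single colouring. As usual, the {\it covering
number} $\tau(\E)$ is the least size of a subset of $V$ that meets every
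member of $\E$.

\subsection{Background}\label{se:background}
Tverberg \cite{Tve66} proved that $T_r(X)$ is non-empty whenever
$n \ge (r-1)(d+1)+1$. The case $r=2$ is Radon's theorem. Reay \cite{Rea68}
began the study of the dimension of the intersection, and his results show
that sufficiently generic sets satisfy:
\begin{equation}\label{eq:generic}
t_r(X) = \max\bigl(0, \ \min(d+1, \ n-(r-1)(d+1))\bigr).
\end{equation}
Weaker genericity assumptions were later considered by Roudneff
\cite{Rou01}. The numbers in (\ref{eq:generic}) add up to exactly $n$.

Without genericity (\ref{eq:generic}) fails. For instance, the $2d$ vertices
of a regular cross-polytope have cascade $d+1,1,\ldots,1$, with $d-1$ ones.
The sum is again the number of points. Kalai proposed that it can never be
smaller, see \cite{Kal00} and \cite{BK22}:

\begin{conjecture}[Cascade conjecture]\label{co:cascade}
Every finite set $X \subseteq \R^d$ has $t(X) \ge |X|$. Equivalently,
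$\sum_{r=1}^{|X|} \dim T_r(X) \ge 0$.
\end{conjecture}

Since $t_r(X) \le d+1$, this would imply Tverberg's theorem. Kadari proved
it for $d \le 2$ in an unpublished thesis, as reported in \cite{BK22}, and
Sober\'on \cite{Sob26} proved it when $T_2(X)$ is zero-dimensional. For
arbitrary sets, Tverberg's theorem applied in the affine hull gives
$t(X) \ge 2\sqrt{n}-1$. We are not aware of an earlier lower bound that is
linear in $n$ with a constant independent of $d$.

It is known that colouring problems can obstruct Tverberg partitions. Onn
\cite{Onn01} related partitions into three parts to edge colourings of
cubic graphs. Our obstruction is of the kind found in Shannon's triangle
with multiple edges \cite{Sha49}, where three sets of equal size overlap
too much to be colourful at once.

\section{Measuring the Cascade}\label{se:measuring}
To test Conjecture~\ref{co: c} we ask how small $t(X)$ can be for a given
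number of points, with no restriction on the dimension. Define:
\begin{equation}\label{eq:sigma}
\sigma(n) = \min \{\, t(X) \ : \ d \ge 0, \ X \subseteq \R^d, \ |X|=n \,\}.
\end{equation}
The vertices of a simplex show that $\sigma(n) \le n$, and the conjecture
says that equality holds. We bound $\sigma(n)$ from above in
Section~\ref{se:cons}, and from below in Section~\ref{se:lower}. The
counterexample does not depend on Section~\ref{se:walls}.

\subsection{Preliminaries}\label{se:prelim}
It is often convenient to replace a point $x \in \R^d$ by the vector
$\hat{x}=(x,1)$, and $X$ by the set $\hat{X}$ of these vectors. Let
$C_r(X)$ be the union of the cones
$\cone(A_1) \cap \cdots \cap \cone(A_r)$ over all pairwise disjoint,
possibly empty, subsets $A_1, \ldots, A_r$ of $\hat{X}$. The non-zero
vectors of $C_r(X)$ are the positive multiples of the vectors $\hat{p}$
with $p \in T_r(X)$. Hence:
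\begin{equation}\label{eq:cone}
t_r(X) = \dim C_r(X).
\end{equation}

For $X \subseteq \R^d$ and $Y \subseteq \R^{d'}$, the vectors
$(\hat{x},\zero)$ and $(\zero,\hat{y})$ with $x \in X$ and $y \in Y$ lie on
an affine hyperplane of $\R^{d+1} \times \R^{d'+1}$ that misses the origin.
We regard them as a set of $|X|+|Y|$ points in $\R^{d+d'+1}$, the {\it
join} $X*Y$.

\begin{lemma}\label{le:join}
For every $r$ we have $t_r(X*Y)=t_r(X)+t_r(Y)$. In particular,
$\sigma(n+n') \le \sigma(n)+\sigma(n')$.
\end{lemma}
\begin{proof}
The cone generated by a subset of the join is the product of a cone
generated in $\hat{X}$ and a cone generated in $\hat{Y}$. Two subsets of
the join are disjoint exactly when they are disjoint in both factors. Thus
$C_r(X*Y)=C_r(X) \times C_r(Y)$, and we apply (\ref{eq:cone}).
\end{proof}

\subsection{Crossing Walls}\label{se:walls}
Suppose that a moving point leaves a colourful simplicial cone through a
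facet. The facet misses one colour. If that colour has a vector on the far
side, the point immediately enters another colourful cone. This is the
variational argument of \cite[Section 3.2]{DHST06}, and it gives the
following relative of B\'ar\'any's Colourful Carath\'eodory Theorem
\cite{Bar82}. We give a full proof because our colours may lie in
low-dimensional subspaces.

\begin{lemma}\label{le:cover}
Let $S_1, \ldots, S_N$ be finite lists of vectors in $\R^N$, each with sum
$\zero$. If there is at least one colourful simplicial cone, then the
colourful simplicial cones cover $\R^N$.
\end{lemma}
\begin{proof}
Their union $K$ is closed and has non-empty interior. Suppose that
$K \ne \R^N$. Call a linear subspace {\it thin} if it is spanned by at most
$N-2$ of the given vectors. There are finitely many thin subspaces, so we
can choose a point $q \notin K$ lying in none of them. Next choose
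$q' \in K$ outside all of the proper subspaces $M+\R q$, where $M$ is thin.
The segment from $q$ to $q'$ then avoids every thin subspace.

Let $z$ be the first point of this segment that belongs to $K$. It lies in
a colourful simplicial cone, say $\cone(s_1, \ldots, s_N)$ with
$s_i \in S_i$, but it is not an interior point of $K$. So at least one
coefficient of $z$ in this basis is zero. As $z$ is in no thin subspace,
exactly one is zero, say that of $s_N$.

Let $H$ be the hyperplane spanned by $s_1, \ldots, s_{N-1}$. Since $S_N$
has sum $\zero$ and $s_N \notin H$, some $s_N' \in S_N$ lies strictly on
the other side of $H$. The colourful simplicial cones obtained by adding
$s_N$ and $s_N'$ to $s_1, \ldots, s_{N-1}$ together contain a neighbourhood
of $z$. This is a contradiction.
\end{proof}

To apply this to partitions we use the lifting of Sarkaria \cite{Sar92}, in
the form given by B\'ar\'any and Onn \cite{BO97}. The result is that $r-1$
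bases are enough to make any $r$ vectors agree.

\begin{lemma}\label{le:level}
Let $r \ge 2$, let $Y$ be a union of $r-1$ disjoint bases of a real vector
space $U$, and let $b_1, \ldots, b_r \in U$. There is a partition of $Y$
into possibly empty sets $A_1, \ldots, A_r$ and a vector $p$ with
$p \in b_i+\cone(A_i)$ for every $i$.
\end{lemma}
\begin{proof}
Let $W$ be the quotient of $U^r$ by the diagonal
$\{(u,\ldots,u) : u \in U\}$. Its dimension is $(r-1)\dim U=|Y|$. For
$y \in Y$, let $y^{(i)} \in W$ be the class of the vector with $y$ in
position $i$ and $\zero$ elsewhere. The list
$S_y=(y^{(1)}, \ldots, y^{(r)})$ has sum $\zero$. Choosing $y^{(j)}$ for
each $y$ in the $j$th basis gives a basis of $W$, so a colourful simplicial
cone exists.

By Lemma~\ref{le:cover}, the class of $-(b_1, \ldots, b_r)$ equals
$\sum_{y \in Y} \lambda_y y^{(i(y))}$ for some indices $i(y)$ and some
$\lambda_y \ge 0$. Put $A_i=\{y \in Y: i(y)=i\}$. The equation says that
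$b_i+\sum_{y \in A_i} \lambda_y y$ does not depend on $i$.
\end{proof}

\subsection{Configurations with a Short Cascade}\label{se:cons}
We now turn a family of sets into a configuration of points. The plan is to
use one coordinate for each set. In that coordinate $s-1$ points are
negative and $s$ points are positive. The negative points are too few to
serve $s$ parts, while the positive points can do so only if they all go to
different parts.

Fix $s \ge 2$ and a family $\E=\{E_1, \ldots, E_d\}$ of $s$-element subsets
of a set $V$ with $m$ elements. Let $e_1, \ldots, e_d$ be the standard basis
of $\R^d$. For $v \in V$ define the {\it incidence point}:
\[
a_v = \sum_{j \,:\, v \in E_j} e_j.
\]
We assume that these $m$ points are distinct and non-zero. To them we add
the {\it axis points} $-e_j, -2e_j, \ldots, -(s-1)e_j$ for
$j=1, \ldots, d$. The resulting set $X_\E \subseteq \R^d$ has
\begin{equation}\label{eq:size}
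n=(s-1)d+m
\end{equation}
points. We first locate its Tverberg points.

\begin{lemma}\label{le:support}
Every point of $T_s(X_\E)$ has at most $c(\E)$ non-zero coordinates. For
$r>s$ we have $T_r(X_\E) \subseteq \{\zero\}$.
\end{lemma}
\begin{proof}
Let $r \ge s$, and let $p$ be an $r$-Tverberg point with parts
$A_1, \ldots, A_r$. Fix a coordinate $j$. Only $s-1$ points of $X_\E$ have
a negative $j$th coordinate, so some part contains none of them. Hence
$p_j \ge 0$.

If $p_j>0$, then every part contains a point whose $j$th coordinate is
positive. The only such points are the $s$ points $a_v$ with $v \in E_j$.
So $r=s$, and each part contains exactly one of them. In particular
$p=\zero$ when $r>s$.

When $r=s$, give $v \in V$ the colour $i$ if $a_v \in A_i$, and colour the
remaining elements arbitrarily. We have just seen that $E_j$ is colourful
whenever $p_j \ne 0$. There are at most $c(\E)$ such indices $j$.
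\end{proof}

Thus after step $s$ the cascade can continue only at the origin. The
covering number controls how long it stays there.

\begin{lemma}\label{le:origin}
If $\zero \in T_r(X_\E)$, then $r \le m-\tau(\E)$.
\end{lemma}
\begin{proof}
Let $A_1, \ldots, A_r$ be the parts, and write $\zero$ as a convex
combination of each. Every axis point has negative coordinate sum, so the
combination for $A_i$ gives positive weight to some incidence point
$a_{v_i}$. The elements $v_1, \ldots, v_r$ are distinct.

If $v_i \in E_j$, then the $j$th coordinate of $a_{v_i}$ must be cancelled,
so $A_i$ contains one of the $s-1$ axis points on the $j$th axis. As the
parts are disjoint, at most $s-1$ of the $v_i$ lie in $E_j$. Therefore
$V \setminus \{v_1, \ldots, v_r\}$ meets every $E_j$, which gives
$m-r \ge \tau(\E)$.
\end{proof}

\begin{proposition}\label{pr:count}
If $m-\tau(\E) \ge s$, then:
\[
t(X_\E) \le |X_\E| - \tau(\E) + c(\E).
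\]
\end{proposition}
\begin{proof}
For $r \le s-1$ we use the trivial bound $t_r \le d+1$. By
Lemma~\ref{le:support}, $T_s$ lies in a finite union of subspaces of
dimension at most $c(\E)$, so $t_s \le c(\E)+1$. By
Lemmas~\ref{le:support} and~\ref{le:origin} we have $t_r \le 1$ for
$s<r \le m-\tau(\E)$, and $t_r=0$ for all larger $r$. Adding up and using
(\ref{eq:size}):
\[
t(X_\E) \le (s-1)(d+1)+(c(\E)+1)+(m-\tau(\E)-s) = n-\tau(\E)+c(\E).
\qedhere
\]
\end{proof}

Conjecture~\ref{co:cascade} therefore predicts that, under these
hypotheses, some colouring makes at least $\tau(\E)$ sets colourful.
Projective spaces over $\F_3$ show that this is wrong.

For $k \ge 2$, let $V$ be the set of points of the $k$-dimensional
projective space over $\F_3$, and let $\E_k$ consist of the complements of
its hyperplanes. The parameters are:
\begin{equation}\label{eq:param}
s=3^k \qquad \text{and} \qquad m=d=\frac{3^{k+1}-1}{2}.
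\end{equation}
Every point misses some hyperplane, and for any two points there is a
hyperplane containing just one of them. So the incidence points are
distinct and non-zero, as required.

\begin{lemma}\label{le:projective}
We have $\tau(\E_k)=k+1$ and $c(\E_k) \le 2$.
\end{lemma}
\begin{proof}
A set of points meets every member of $\E_k$ exactly when it lies in no
hyperplane, that is, when it spans the space. This gives $\tau(\E_k)=k+1$.

Suppose that three distinct members $E,E',E''$ are colourful in the same
colouring with $s$ colours. Let $Q$ be the set of points that lie in at
least two of them. Any two points of $Q$ lie in a common member, since two
$2$-element subsets of $\{E,E',E''\}$ must intersect. Hence the points of
$Q$ all have different colours, and $|Q| \le s$.

Now we count $Q$. The three hyperplanes are given by pairwise
non-proportional linear forms $f,f',f''$ on $\F_3^{k+1}$. The points of $Q$
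correspond to the pairs $\pm x$ of vectors on which at least two of the
forms are non-zero. There are two cases.

If the forms are linearly independent, then $(f,f',f'')$ takes each value
in $\F_3^3$ exactly $3^{k-2}$ times. Of these values, $8+12=20$ have at
least two non-zero entries. So $|Q|=10 \cdot 3^{k-2}>s$.

Otherwise the forms span a two-dimensional space, and any two of them span
it. A vector outside their common kernel is then a zero of at most one of
them. So $|Q|=(3^{k+1}-3^{k-1})/2=4 \cdot 3^{k-1}>s$.

Both cases contradict $|Q| \le s$.
\end{proof}

\begin{corollary}\label{co:counter}
For each $k \ge 2$, the set $X_k=X_{\E_k}$ consists of
$3^k(3^{k+1}-1)/2$ points in dimension $(3^{k+1}-1)/2$, and satisfies:
\[
t(X_k) \le |X_k|-(k-1).
\]
In particular, Conjecture~\ref{co:cascade} is false.
\end{corollary}
\begin{proof}
By (\ref{eq:size}) and (\ref{eq:param}) there are $sd$ points. The
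hypothesis of Proposition~\ref{pr:count} reads $(3^k-1)/2 \ge k+1$, which
holds for $k \ge 2$. Now apply Lemma~\ref{le:projective}.
\end{proof}

\subsection{Bounding $\sigma(n)$ from Below}\label{se:lower}
Our next aim is to show that at most half of the conjectured total can be
lost. Lemma~\ref{le:level} lets us do this using only the linear
dependencies among the vectors of $\hat{X}$. We set aside some bases to
give the parts a large dimension, and spend the others on making the parts
meet.

\begin{lemma}\label{le:bases}
Let $r \ge 2$. Suppose that $B_1, \ldots, B_{2r-2}$ and $J$ are pairwise
disjoint subsets of $\hat{X}$, that each $B_i$ is a basis of the same
subspace $U$, and that $J \subseteq U$ is linearly independent. Then
$t_r(X) \ge |J|$.
\end{lemma}
\begin{proof}
For $i \le r-1$ let $b_i$ be the sum of the vectors in $B_i$, and let $b_r$
be the sum of the vectors in $J$. Apply Lemma~\ref{le:level} with
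$Y=B_r \cup \cdots \cup B_{2r-2}$ to obtain $A_1, \ldots, A_r$ and $p$.

If $u \in \lin(J)$ is small enough, then $b_i+u \in \cone(B_i)$ for
$i \le r-1$, and $b_r+u \in \cone(J)$. Hence $p+u$ lies in the cones of the
$r$ disjoint sets
\[
B_1 \cup A_1, \ \ldots, \ B_{r-1} \cup A_{r-1}, \ J \cup A_r.
\]
So $C_r(X)$ contains a neighbourhood of $p$ in $p+\lin(J)$, and the claim
follows from (\ref{eq:cone}).
\end{proof}

To find the bases we use the matroid union theorem of Nash-Williams and
Edmonds, see \cite[Chapter 11]{Oxl11}. For $\ell \ge 1$ it states that the
subsets of $\hat{X}$ which are unions of $\ell$ linearly independent sets
are the independent sets of a matroid $M_\ell$, whose rank is:
\begin{equation}\label{eq:union}
u_\ell = \min_{F \subseteq \hat{X}}
   \bigl( |\hat{X} \setminus F| + \ell \cdot \rank(F) \bigr).
\end{equation}
The same formula gives $u_0=0$. Put $\rho_\ell=u_\ell-u_{\ell-1}$. As a
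minimum of affine functions of $\ell$, the right side of (\ref{eq:union})
is concave. Also $u_\ell=n$ for $\ell \ge n$. Therefore:
\begin{equation}\label{eq:rho}
\rho_1 \ge \rho_2 \ge \cdots \ge 0 \qquad \text{and} \qquad
\rho_1+\rho_2+\cdots=n.
\end{equation}

\begin{proposition}\label{pr:rho}
For every $r \ge 1$ we have $t_r(X) \ge \rho_{2r-1}$.
\end{proposition}
\begin{proof}
For $r=1$ both sides equal $\rank(\hat{X})$. Let $r \ge 2$ and
$\ell=2r-2$. Extend a basis of $M_\ell$ to a basis $Z$ of $M_{\ell+1}$.
Write $Z$ as a disjoint union $I \cup J$, with $I$ independent in $M_\ell$
and $J$ linearly independent. Move elements from $J$ to $I$ for as long as
$I$ stays independent in $M_\ell$. Since $Z$ contains a basis of $M_\ell$,
we finish with $|I|=u_\ell$, and so $|J|=\rho_{\ell+1}$.

Split $I$ into disjoint linearly independent sets $I_1, \ldots, I_\ell$,
and let $F$ attain the minimum in (\ref{eq:union}). Then:
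\[
u_\ell = |I \setminus F| + \sum_{i=1}^{\ell} |I_i \cap F|
  \le |\hat{X} \setminus F| + \ell \cdot \rank(F) = u_\ell.
\]
Equality forces each $B_i=I_i \cap F$ to be a basis of $U=\lin(F)$. It also
forces $\hat{X} \setminus F \subseteq I$, whence $J \subseteq F$.
Lemma~\ref{le:bases} now gives $t_r(X) \ge |J|=\rho_{2r-1}$.
\end{proof}

\begin{corollary}\label{co:half}
Every finite set $X \subseteq \R^d$ has $t(X) \ge |X|/2$.
\end{corollary}
\begin{proof}
By Proposition~\ref{pr:rho} and (\ref{eq:rho}),
$t(X) \ge \rho_1+\rho_3+\rho_5+\cdots \ge n/2$.
\end{proof}

\subsection{The Thirteen-dimensional Case}\label{se:13}
The smallest of our examples, $X_2$, is easy to write out. Take the
projective plane of order three with point set $\Z_{13}$ and lines
$L_j=j+\{0,1,3,9\}$. Index the coordinates of $\R^{13}$ by $\Z_{13}$. The
configuration consists of:
\begin{itemize}
\item the $13$ points $a_v \in \{0,1\}^{13}$, where the $j$th coordinate of
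$a_v$ is $1$ exactly when $v \notin L_j$;
\item the $104$ points $-ie_j$, where $1 \le i \le 8$ and $j \in \Z_{13}$.
\end{itemize}

Here $s=9$. Given three lines, at most three points of the plane lie on
more than one of them. Among the remaining ten or more points, any two both
miss one of the three lines. It would take ten colours to make the
complements of all three lines colourful, and we have only nine. So a
$9$-Tverberg point has at most two non-zero coordinates.

Any two points of the plane lie on a line. Thus any $11$ points include the
complement of a line, and the origin is not an $11$-Tverberg point. We
obtain the following bounds:
\[
\begin{array}{c|c|c|c|c}
r & 1, \ldots, 8 & 9 & 10 & 11, \ldots, 117 \\ \hline
\dim T_r(X_2) & \le 13 & \le 2 & \le 0 & -1
\end{array}
\]
Hence $\sum_{r=1}^{117} \dim T_r(X_2) \le 104+2+0-107=-1$, that is,
$t(X_2) \le 116$.

\section{Conclusions}\label{se:conclusions}
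We can now bound the shortest cascade from both sides. Recall that
$\sigma(n)$ is the least value of $\sum_{r \ge 1} (1+\dim T_r(X))$ over all
sets $X$ of $n$ points, and that the cascade conjecture is the statement
$\sigma(n)=n$.

\begin{theorem}\label{th:main}
The cascade conjecture fails in every dimension $d \ge 13$, for sets that
affinely span $\R^d$. Moreover, for every $n \ge 1$:
\[
\frac{n}{2} \le \sigma(n) \le n-\left\lfloor \frac{n}{117} \right\rfloor.
\]
\end{theorem}
\begin{proof}
The set $X_2$ affinely spans $\R^{13}$ and has $t(X_2) \le |X_2|-1$. By
Lemma~\ref{le:join}, taking the join with a single point adds one to the
dimension, to the number of points and to $t$. This proves the first
statement. For the upper bound, take the join of $\lfloor n/117 \rfloor$
copies of $X_2$ and as many single points as are needed to reach $n$. The
lower bound is Corollary~\ref{co:half}.
\end{proof}

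\begin{remark}\label{re:radon}
Radon's theorem says that $t_1(X)<|X|$ implies $T_2(X) \ne \emptyset$. The
cascade conjecture would have extended this to the statement that
\begin{equation}\label{eq:implies}
t_1(X)+\cdots+t_r(X)<|X| \quad \text{implies} \quad
T_{r+1}(X) \ne \emptyset.
\end{equation}
The set $X_2$ shows that (\ref{eq:implies}) is false for every $r \ge 10$.
\end{remark}

\section{Open Questions}\label{se:open}
Since $\sigma$ is subadditive, the ratio $\sigma(n)/n$ has a limit.
Theorem~\ref{th:main} places it between $1/2$ and $116/117$, and we have no
reason to think that either bound is sharp.

\begin{question}\label{q:limit}
What is $\lim_{n \to \infty} \sigma(n)/n$?
\end{question}

Our construction needs both many dimensions and many parts. It leaves a gap
above Kadari's planar result, and it does not decide the case $r=2$ of
(\ref{eq:implies}), which is singled out in \cite{BK22}.

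\begin{question}\label{q:small}
Does Conjecture~\ref{co:cascade} hold in any of the dimensions
$3 \le d \le 12$? For which $r$ with $2 \le r \le 9$ does
(\ref{eq:implies}) hold?
\end{question}

There is also a weak form of the cascade conjecture, in which each $T_r(X)$
is replaced by its convex hull, see \cite{BS18}. The set $X_2$ does not
refute it, because $T_9(X_2)$ reaches along every coordinate axis.

To see this, fix $j$. Put the nine points $a_v$ with $v \notin L_j$ in
different parts, and add to the ninth part a point $a_w$ with $w \in L_j$.
Give each of the first eight parts an axis point on the $j$th axis. For any
other coordinate, at most seven parts contain a point that is positive in
that coordinate, and we give each of them an axis point on that axis. Every
part now has both $\zero$ and a positive multiple of $e_j$ in its convex
hull. Thus $\conv(T_9(X_2))$ has dimension $13$, although $T_9(X_2)$ itself
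has dimension at most $2$.

\begin{question}\label{q:weak}
Is $\sum_{r=1}^{|X|} \dim \conv(T_r(X)) \ge 0$ for every finite set
$X \subseteq \R^d$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bar82}
I.~B\'ar\'any, A generalization of Carath\'eodory's theorem,
{\it Discrete Math.} {\bf 40} (1982), 141--152.

\bibitem{BK22}
I.~B\'ar\'any and G.~Kalai, Helly-type problems,
{\it Bull. Amer. Math. Soc.} {\bf 59} (2022), 471--502.

\bibitem{BO97}
I.~B\'ar\'any and S.~Onn, Colourful linear programming and its relatives,
{\it Math. Oper. Res.} {\bf 22} (1997), 550--567.

\bibitem{BS18}
I.~B\'ar\'any and P.~Sober\'on, Tverberg's theorem is 50 years old: a
survey, {\it Bull. Amer. Math. Soc.} {\bf 55} (2018), 459--492.

\bibitem{DHST06}
A.~Deza, S.~Huang, T.~Stephen and T.~Terlaky, Colourful simplicial depth,
{\it Discrete Comput. Geom.} {\bf 35} (2006), 597--615.

\bibitem{Kal00}
G.~Kalai, Combinatorics with a geometric flavor,
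{\it Geom. Funct. Anal.}, Special Volume, Part II (2000), 742--791.

\bibitem{Onn01}
S.~Onn, The Radon-split and the Helly-core of a point configuration,
{\it J. Geom.} {\bf 72} (2001), 157--162.

\bibitem{Oxl11}
J.~Oxley, {\it Matroid Theory}, second edition, Oxford University Press,
2011.

\bibitem{Rea68}
J.~R.~Reay, An extension of Radon's theorem,
{\it Illinois J. Math.} {\bf 12} (1968), 184--189.

\bibitem{Rou01}
J.-P.~Roudneff, Partitions of points into simplices with $k$-dimensional
intersection, Parts I and II, {\it European J. Combin.} {\bf 22} (2001),
733--743 and 745--765.

\bibitem{Sar92}
K.~S.~Sarkaria, Tverberg's theorem via number fields,
{\it Israel J. Math.} {\bf 79} (1992), 317--320.

\bibitem{Sha49}
C.~E.~Shannon, A theorem on coloring the lines of a network,
{\it J. Math. Physics} {\bf 28} (1949), 148--151.

\bibitem{Sob26}
P.~Sober\'on, Tverberg cores and Kalai's cascade conjecture, preprint, 2026.
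(Cited from memory; not used in any proof.)

\bibitem{Tve66}
H.~Tverberg, A generalization of Radon's theorem,
{\it J. London Math. Soc.} {\bf 41} (1966), 123--128.

\end{thebibliography}

\end{document}
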